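\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\I}{\mathbb I}
\newcommand{\K}{\mathbb K}\newcommand{\EE}{\mathbb E}\newcommand{\UU}{\mathbb U}
\newcommand{\tUi}{\widetilde{\mathbf U}^\imath}
\newcommand{\ca}{\mathcal A}\newcommand{\cd}{\mathcal D}\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}\newcommand{\cg}{\mathcal G}\newcommand{\ch}{\mathcal H}
\newcommand{\cj}{\mathcal J}\newcommand{\ck}{\mathcal K}\newcommand{\cl}{\mathcal L}
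\newcommand{\cm}{\mathcal M}\newcommand{\co}{\mathcal O}\newcommand{\cs}{\mathcal S}
\newcommand{\cz}{\mathcal Z}
\newcommand{\ff}{\mathbf f}\newcommand{\bd}{\mathbf d}\newcommand{\bj}{\mathbf j}
\newcommand{\fM}{\mathfrak M}\newcommand{\fX}{\mathfrak X}\newcommand{\fR}{\mathfrak R}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Kl}{Kl}

\begin{document}

\title[Positive bases of affine $\imath$quantum groups]{Positive bases of affine $\imath$quantum groups and quantum loop algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B37, 16G20.}
\keywords{dual canonical bases, $\imath$quantum groups, quantum loop algebras, Hall algebras, perverse sheaves}

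\begin{abstract}
We prove that the $\imath$quantum group of every connected acyclic affine $\imath$quiver has a basis which lifts Lusztig's dual canonical basis, is bar-invariant, is permuted by the relative braid group, and has structure constants in $\N[v^{1/2},v^{-1/2}]$. This covers all split affine types ADE, among them the $q$-Onsager algebra. The same holds for the quantum loop algebra of every type ADE, with no central extension. The basis is obtained by correcting the dual basis of a family of intersection complexes on the module varieties of the $\imath$quiver algebra. For affine Drinfeld doubles at generic level, no such basis exists.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Lusztig's canonical basis \cite{Lus93} and its dual are bases of one half of a quantum group. In type ADE, Qin \cite{Qin} extended the dual basis to the whole Drinfeld double, and Lu and Wang \cite{LW21} extended it to quasi-split universal $\imath$quantum groups $\tUi$. Lu and Pan \cite{LP1,LP2} identified these geometric bases with bases defined through $\imath$Hall algebras. The resulting dual canonical basis has four properties: it is integral, positive, bar-invariant and braid-invariant. All of these except positivity were then established for quasi-split $\imath$quantum groups of every finite type in \cite{CLPRW}.

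In \cite[\S1.4]{LP2}, Lu and Pan expect bases with these properties in other types. They single out affine $\imath$quantum groups, and they ask for a construction by perverse sheaves in Kac--Moody type. A basic difficulty is that the scalar products of dual canonical basis elements acquire denominators outside finite type. For this reason the double canonical bases of Berenstein and Greenstein \cite{BG} involve cyclotomic multipliers there, and they are not braid-invariant in general. Positivity is known for the modified quantum groups of symmetric type \cite{FH} and for $K$-theoretic Coulomb branches \cite{CW}, which are different algebras.

\subsection{Goal}
Our aim is to construct bases with all four properties in affine type. We also determine what the intersection complexes give without any correction.

\subsection{Main results}
Let $(Q,\varrho)$ be an acyclic quiver with an involution and with vertex set $\I$. We assume that $Q$ is connected of affine type ADE, or that it consists of two copies of such a quiver exchanged by $\varrho$ (the \emph{diagonal} case). Let $\delta$ be the minimal imaginary root of a component, and put
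\[\UU=\tUi/(\K_\delta-\K_{\varrho\delta}).\]
Thus $\UU=\tUi$ if $Q$ is connected, and $\UU$ is the Drinfeld double at level zero in the diagonal case. Below, $b$ runs over Lusztig's canonical basis, $|b|$ is its degree, and $\alpha$ runs over $\Z^\I/\Z(\delta-\varrho\delta)$.

We pull back Lusztig's sheaves along the homology map from modules over the $\imath$quiver algebra to representations of $Q$, and we take intermediate extensions.

\begin{mainthm}[Theorem~\ref{thm:IC}]
These complexes are dual to a bar-invariant and braid-invariant basis $\{\K_\alpha\diamond C_b\}$ of $\UU$. The generators $B_i$ act on it, on both sides, with coefficients in $\N[v^{\pm1/2}]$.
\end{mainthm}

For a general product the usual proof of positivity breaks down. The restriction of one of these complexes contains sheaves supported on the diagonal of $\PP^1\times\PP^1$, where $\PP^1$ parametrizes the tubes, and such sheaves are not external products. The main result repairs this.

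\begin{mainthm}[Theorem~\ref{thm:main}]
The algebra $\UU$ has a basis $\{\K_\alpha\diamond\mathbf C_b\}$ with the following properties.
\begin{enumerate}
\item All structure constants belong to $\N[v^{1/2},v^{-1/2}]$.
\item Every element is bar-invariant.
\item The relative braid group permutes the basis.
\item The basis lifts Lusztig's dual canonical basis. Moreover $\mathbf C_b=C_b$ unless $|b|\geq\delta+\varrho\delta$. In particular, it contains the basis of \cite{LP2} for every Dynkin sub-$\imath$quiver.
\end{enumerate}
\end{mainthm}

\begin{mainthm}[Corollary~\ref{cor:loop}, Proposition~\ref{prop:level}]
The quantum loop algebra of any type ADE has a basis satisfying (1)--(3) which contains the rescaled dual canonical bases of both halves. In the diagonal case, the relation $\K_\delta=\K_{\varrho\delta}$ cannot be omitted from Theorem~B: without it no lift of the dual canonical basis has integral structure constants.
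\end{mainthm}

The proof has three steps. First, the Hall algebra of $Q$ is the tensor product of the composition algebra and a central cuspidal algebra \cite{SV,HX}. We show that all our intersection complexes have the same cuspidal factor, an explicit Gaussian. Second, we integrate families of intersection complexes over products of projective lines. This gives positive operators which commute with the braid group and satisfy a Leibniz inequality. The families needed for the exceptional tubes are built from Kloosterman sheaves. Third, we show that these operators dominate every error term, so that a sufficiently large correction by them makes all structure constants positive at once.

We use the descriptions of primitive elements due to Schiffmann \cite{Sch}, Hubery \cite{Hu} and Hennecart \cite{He}. The construction of central elements by nearby cycles is an idea of Gaitsgory \cite{Ga}.

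\subsection{Perspectives}
The correction in Theorem~B depends on a sequence of sufficiently large Laurent polynomials, so the theorem asserts existence and not uniqueness. It would be interesting to single out a smallest choice. Affine Satake diagrams in which some vertex is adjacent to its image are not treated here, and neither are indefinite types.

\subsection{Organization}
Section~\ref{sec:iqg} fixes notation. Section~\ref{sec:tame} describes the cuspidal classes of an affine quiver. Theorem~A is proved in \S\ref{sec:IC}. The positive operators are constructed in \S\ref{sec:op}, and Theorems~B and~C are proved in \S\ref{sec:main}.

\section{$\imath$Quantum groups and $\imath$Hall algebras}\label{sec:iqg}

Let $\langle-,-\rangle$ be the Euler form of $Q$ and $(-,-)$ its symmetrization. Write $[n]=(v^n-v^{-n})/(v-v^{-1})$. A module over the $\imath$quiver algebra $\Lambda^\imath$ is a representation $M$ of $Q$ with a morphism $\varepsilon:M\to\varrho M$ such that $\varrho(\varepsilon)\varepsilon=0$. Its \emph{rank} $\alpha$ is the dimension vector of $M/\ker\varepsilon$. Its homology $H(M)$ is a representation of $Q$ of dimension $\dim M-\alpha-\varrho\alpha$.

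We use the generators $B_i,\K_i^{\pm1}$ of $\tUi$ normalized as in \cite[\S2]{LP2}. The bar-involution is the anti-automorphism fixing them and inverting $v^{1/2}$. The algebra is graded by $\deg B_i=\alpha_i$ and $\deg\K_i=\alpha_i+\alpha_{\varrho i}$. For $x$ of degree $\bd$, put $\K_\alpha\diamond x=v^{\frac12(\alpha-\varrho\alpha,\bd)}\K_\alpha x$. We need two results of Lu and Wang, which we state in this normalization.

\smallskip
\noindent(H1) \cite{LW23}. The $\imath$Hall algebra over $\F_q$, with $v^2=q$, has the product
\[[M]*[N]=v^{\langle M,N\rangle}|\Hom_{\Lambda^\imath}(M,N)|^{-1}\sum_{\xi\in\Ext^1_{\Lambda^\imath}(M,N)}[L_\xi],\]
where $L_\xi$ is the middle term of $\xi$. Modules with the same rank and homology are identified, and the acyclic ones are inverted. The algebra $\tUi$ embeds in it. The embedding sends $B_i$ to $v^{-1/2}[S_i]$ and $\K_\alpha$ to the acyclic class of rank $\alpha$.

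\smallskip
\noindent(H2) \cite{LW22}. If $i$ is a sink, the reflection functor at $\{i,\varrho i\}$ induces an isomorphism of $\imath$Hall algebras. It restricts to the relative braid symmetry $\mathbf T_i$ of $\tUi$. It acts on homology by the derived reflection functor, and on the $\K_\alpha$ by the reflection of the root lattice. It sends $B_j$ to $\K_j^{-1}\diamond B_{\varrho j}$ for $j\in\{i,\varrho i\}$, and $[S_j]$ to the class of the reflected module for the other $j$.

\section{Sheaves on affine quivers}\label{sec:tame}

\subsection{Grothendieck groups}
We work over $\ov\F_p$ and identify $\ov\Q_\ell$ with $\mathbb C$. Put $\ca=\Z[v^{\pm1}]$. The square root $v^{1/2}$ is adjoined whenever a twist requires it. A \emph{simple sheaf} on a quotient stack $\mathfrak Y$ is a simple perverse sheaf having a pure model of weight $0$ over a finite field. Let $K(\mathfrak Y)$ be the free $\ca$-module on the simple sheaves. Its elements are called \emph{integral} inside $K(\mathfrak Y)\otimes\Q(v)$.

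A mixed complex has a class in $K(\mathfrak Y)$, to which a constituent of weight $j$ of ${}^pH^k$ contributes with coefficient $(-1)^k(-v)^j$. Pure complexes of weight $0$ have classes $\geq0$. All inequalities in this paper are coefficientwise. We prove identities between classes by comparing trace functions of models over all extensions $\F_q$ of a finite field, with $v=-\sqrt q$.

The bar-involution fixes simple sheaves and inverts $v$. It is Verdier duality followed by complex conjugation of trace functions. Let $\cl$ be the span of the simple sheaves over the rational functions regular at $v=\infty$. The symbol $\equiv$ denotes congruence modulo $v^{-1}\cl$. For the norm $\|f\|^2=\sum_y|f(y)|^2/|\Aut y|$, simple sheaves become orthonormal as $q\to\infty$; see \cite[Ch.~1]{Ka05} for these facts. So a class lies in $\cl$ exactly when it has a model of bounded norm, and in $v^{-1}\cl$ exactly when it has a model whose norm tends to $0$.

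\subsection{The cuspidal factor}
Let $\fM=\coprod\fM_\bd$ be the stack of representations of $Q$. For a variety $T$ put $\ck(T)=\bigoplus_\bd K(\fM_\bd\times T)$, and omit $T$ if it is a point. The Hall product and coproduct are
\[(fg)(L)=\sum_{N\subset L}v^{\langle L/N,N\rangle}f(L/N)g(N),\qquad
r(f)(M,N)=\frac{v^{\langle M,N\rangle}}{|\Hom(M,N)|}\sum_{\xi\in\Ext^1(M,N)}f(L_\xi).\]
Products are external in the parameters, so $\ck(T)\ck(T')\subset\ck(T\times T')$. The elements $\theta_i=v1_{S_i}$ generate Lusztig's $\Q(v)$-algebra $\ff$. Its canonical basis $\mathbf B$ consists of simple sheaves and spans $\ff_\ca$.

Let $\cz(T)\subset\ck(T)\otimes\Q(v)$ be the joint kernel of Lusztig's derivations ${}_ir$. Over $\F_q$ this kernel is a polynomial algebra on central primitive functions, which are supported on regular modules and have imaginary degrees. It is also the joint kernel of the opposite derivations $r_i$. The Hall algebra is its orthogonal tensor product with the composition algebra \cite{SV,HX,He}.

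The orthogonal projection $\pi$ onto this kernel is given by universal formulas in the $\theta_i$ and ${}_ir$. Hence
\[\ck(T)\otimes\Q(v)=\ff\otimes\cz(T).\]
The map $\pi$ is multiplicative, kills the $\theta_i$ and commutes with bar. The class $\pi f$ depends only on the restriction of $f$ to the open substack $\fR$ of regular modules. We write $\Delta$ for the restriction of $r$ to $\cz$. All of this also applies to $Q\sqcup Q$, that is, to $\fM\times\fM$.

Call a simple sheaf \emph{highest} if it is not in $\sum_i\theta_i\ck(T)\otimes\Q(v)$. Call a class \emph{effective} if it is an $\N$-combination of the $\pi\cg$ with $\cg$ highest.

\begin{lemma}\label{lem:crystal}
(1) The map $\pi$ kills the simple sheaves which are not highest. Every simple sheaf is congruent to $b\,\pi\cg$ for a unique $b\in\mathbf B$ and a unique highest $\cg$. All pairs $(b,\cg)$ occur, and $\pi\cg\equiv\cg$.

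(2) Products of effective classes are effective.
\end{lemma}

\begin{proof}
(1) The proof of \cite[10.3.2]{Lus93} uses only equivariance, the Fourier transform and the decomposition theorem. It therefore applies to all simple sheaves, and shows that each $\theta_i^n\ck(T)\otimes\Q(v)$ is spanned by simple sheaves. Together with almost orthonormality, this implies by \cite[Ch.~16]{Lus93} that the simple sheaves form a crystal basis for the Kashiwara operators attached to $(\theta_i,{}_ir)$.

The kernel of the orthogonal projection $\pi$ is spanned by the sheaves which are not highest. Thus $\pi\cg\equiv\cg$ for highest $\cg$. The Kashiwara operators commute with multiplication by $\cz(T)$, so the component of $\cg$ in the crystal is $\mathbf B\,\pi\cg$. Uniqueness follows from orthogonality.

(2) A product of effective classes is a bar-invariant $\N[v^{\pm1}]$-combination of the $\pi\cg$. Over $\F_q$ the cuspidal algebra is the Fock space of its primitive elements, so in each degree its multiplication has norm bounded independently of $q$. The product therefore lies in $\cl$, and its coefficients are constant.
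\end{proof}

The degree of $\cg$ in (1) is called the \emph{cuspidal degree} of the simple sheaf.

\subsection{Alphabets attached to tubes}
An \emph{alphabet} $a$ in a ring is a homomorphism $g\mapsto g[a]$ from the ring of symmetric functions to it. We use the usual sums, products and plethysms of commuting alphabets, with $p_r[v]=v^r$. Put
\[\Exp(a)=\sum_nh_n[a]=\exp\sum_rp_r[a]/r.\]
An alphabet is integral if all $h_n[a]$ are integral. These operations preserve integrality.

We give the next definitions for a connected $Q$. In the diagonal case they are made for each component, and we take unions or sums over the two components.

Fix an embedding of the Kronecker modules as in \cite[\S2]{He}. Their regular part is an open substack $\fR^0\subset\fR$, and the tubes are indexed by the closed points $x\in\PP^1$. The tube at $x$ is the category of nilpotent representations of a cyclic quiver with $e_x$ vertices. In it, $\fR^0$ is the locus where all arrows except a fixed one are invertible. Put $\EE=\{x\mid e_x>1\}$, choose a rational point $o\notin\EE$, and let $A=\EE\cup\{o\}$.

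Define the commuting alphabets $\ell_x$ by letting $v^{-n}h_n[\ell_x]$ be the characteristic function of the modules of dimension $n\delta$ in $\fR^0$ supported at $x$. Then $\|p_r[\ell_x]\|^2=r\deg x/(1-q^{-r})$ when $\deg x$ divides $r$. For $y\in\PP^1(\F_{q^r})$ lying over $x$, put $\ell_{y,r}=p_r[\ell_x]/\deg x$.

We use Springer theory in the following form. On $\fR\times(\PP^1\setminus\EE)^n$, the product $\ell_{y_1,1}\cdots\ell_{y_n,1}$ is the class of a shifted $S_n$-equivariant pure perverse sheaf. The trace of Frobenius composed with a permutation is
\begin{equation}\label{eq:springer}
\prod_{\text{cycles}}\ell_{y,r},
\end{equation}
where $r$ is the length of the cycle and $y$ is one of its coordinates. Also, the $s_\lambda[\ell_o]$ are simple sheaves on $\fR$.

\begin{lemma}\label{lem:tube}
For $x\in\EE$, the nearby cycles of $\ell_y$ on $\fR$, as $y\to x$, form an integral alphabet $c_x$. It restricts to $\ell_x$ on $\fR^0$. The element $p_r[c_x]$ spans the primitive elements of degree $r\delta$ in the Hall algebra of the tube, and
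\[\|p_r[c_x]\|^2=\frac{q^{re_x}-1}{q^r-1}\,\|p_r[\ell_x]\|^2.\]
\end{lemma}

\begin{proof}
Nearby cycles commute with external products, proper direct images and hyperbolic restriction \cite{Ri}. So $c_x$ is an alphabet, and $\Exp(c_x)$ is group-like in the Hall algebra of the tube. On $\fR^0$ the family is trivial, which gives the restriction. The primitive elements of degree $r\delta$ form a line \cite{Sch}.

Put $e=e_x$. By \cite{Hu}, the series with coefficients
\[\mathbf c_n=\sum_M(-1)^{n+\dim\End M}|\Aut M|\,1_M\]
is group-like, where $M$ runs over the modules of dimension $n\delta$ in the tube with multiplicity-free regular socle. On $\fR^0$ only the uniserial module remains, and $\mathbf c_n$ restricts to $h_n[(v-v^{-1})\ell_x]$. Hence $\mathbf c_n=h_n[(v-v^{-1})c_x]$.

It remains to compute $\|\mathbf c_n\|^2=\sum_M|\Aut M|$. Unroll $M$ into an $e$-periodic family of intervals in $\Z$. This is a juggling pattern with $n$ balls. If there are $k$ intervals and $\mathrm{cr}$ crossings per period, then $|\Aut M|=(q-1)^kq^{\mathrm{cr}}$. We count as in \cite{ER}. At each of the $e$ times, either nothing happens, or one interval ends and a new one begins which outlasts exactly $j$ of the other $n-1$. This creates $j$ crossings. Patterns correspond to the sequences of choices in which $j=n-1$ occurs at least once. So $\|\mathbf c_n\|^2=q^{ne}-q^{(n-1)e}$, which gives $\|p_r[(v-v^{-1})c_x]\|^2=r(q^{re}-1)$.
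\end{proof}

For $a\in A$ put $z_a=v^{e_a-1}\pi\ell_a$ and $\phi_a=v^{e_a-1}\ell_a-z_a$. For a multipartition $\lambda$ indexed by $A$, put $s_\lambda[z]=\prod_as_{\lambda^a}[z_a]$. Define
\[\sigma_x=[e_x]z_x-z_o\quad(x\in\EE),\qquad \sigma_o=[2]z_o-\sum_{x\in\EE}[e_x-1]z_x.\]
The determinant of these linear forms is
\begin{equation}\label{eq:det}
\mathrm{det}=\prod_{x\in\EE}[e_x]\cdot\Big([2]-\sum_{x\in\EE}\frac{[e_x-1]}{[e_x]}\Big).
\end{equation}
It is a bar-invariant Laurent polynomial of degree $\mathsf r=1+\sum(e_x-1)$. It does not vanish at $v=\pm1$, because $\sum(1-1/e_x)<2$.

Let $\varrho$ act on $\EE$ through its action on tubes. Let it send $o$ to the point $o$ of the image component. Put
\[G=\sigma_o\otimes z_{\varrho o}+\sum_{x\in\EE}[e_x-1]\sigma_x\otimes z_{\varrho x}=\sum_{a,b\in A}G_{ab}\,z_a\otimes z_b.\]
The matrix $(G_{ab})$ is symmetric and bar-invariant. We write $G(-,-)$ for the associated bilinear form.

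Consider a formal series $\zeta$ in auxiliary variables or alphabets, with constant term $1$ and coefficients in the spaces $\cz(T)$. We say that $u$ \emph{splits} $\zeta$ if $u$ has constant term $1$, has coefficients in $\ff\otimes K(T)$, and $u\zeta$ is integral. Products and inverses of split series are split. For example, $\Exp(\sum y_a\phi_a)$ splits $\Exp(\sum y_az_a)$, by part (1) of the next lemma.

Finally, let $\Theta=\sum_M|\Aut M|\,1_M\otimes1_M$ be the canonical element of the Hall algebra. It is the class of the direct image with compact support of the constant sheaf under the diagonal of $\fM$. Let $\Theta^\ff$ be the canonical element of $\ff$.

\begin{lemma}\label{lem:cusp}
(1) The $p_r[z_a]$ are primitive, the $\phi_a$ take values in $\ff$, and $\pi c_x=[e_x]z_x$. For $y\notin\EE$ we have $\ell_{y,r}-\pi\ell_{y,r}=p_r[\phi_o]$.

(2) Each $s_\lambda[z]$ is effective up to a sign depending only on $(|\lambda^a|)_a$.

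(3) The alphabets $\sigma_a$ are integral.

(4) We have $(1\otimes\varrho)\Theta=(1\otimes\varrho)\Theta^\ff\cdot\Exp((v-v^{-1})\Omega)$ for an alphabet $\Omega$ with values in $\cl$. The trace function of $p_r[\Omega]$ is a symmetric tensor of primitive elements. The alphabet $\Omega+G$ is integral, and $\Exp(w\Omega)$ is split for an auxiliary alphabet $w$.
\end{lemma}

\begin{proof}
(1) Put $c_x=\ell_x$ for $x\notin\EE$, and define $c_{y,r}$ in the same way as $\ell_{y,r}$. By \cite[Theorem~1.1]{He}, the cuspidal primitive elements of degree $r\delta$ form a hyperplane in the span of the $c_{y,r}$. This hyperplane is orthogonal to $\sum_y\ell_{y,r}$, which lies in $\ff$ by the Kronecker case. That sum has the same nonzero scalar product with every $c_{y,r}$. So the hyperplane is spanned by the differences $c_{y,r}-\ell_{o,r}$.

The adjoints of multiplication by cuspidal primitive elements are derivations with joint kernel $\ff$. If a module of $\fR^0$ has a regular quotient of dimension in $\N\delta$, then the quotient and the kernel lie in $\fR^0$. Hence $\Exp(\ell_x)$ is an eigenvector of all these derivations. It follows that $p_r[\pi\ell_x]$ is primitive and that $\ell_x-\pi\ell_x$ takes values in $\ff$. Projecting $p_r[\ell_x]$ first onto the line of $p_r[c_x]$, we get $\pi c_x=v^{e_x-1}[e_x]\pi\ell_x$ from Lemma~\ref{lem:tube}.

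(2) The alphabet $z_o$ is bar-invariant. So is $\pi c_x$, because the weight filtration on the nearby cycles of a pure sheaf is the monodromy filtration. Thus every $z_a$ is bar-invariant. The description of the hyperplane gives $(p_r[z_a],p_r[z_b])\to r\delta_{ab}$ as $q\to\infty$. So $s_\lambda[z]$ is the projection of an integral class, is bar-invariant, and has norm tending to $1$. It is therefore $\pm\pi\cg$ for one highest $\cg$. A monomial in the $p_1[z_a]$ is a positive combination of all the $s_\lambda[z]$ of its multidegree. By Lemma~\ref{lem:crystal}(2), their signs agree.

(3) We have $\sum_y\pi\ell_{y,r}=0$. Together with (1), this gives
\begin{equation}\label{eq:sigma}
\sigma_x=c_x-\ell_o,\qquad v\sigma_o+\sum_{x\in\EE}\sigma_x=(v^2+1-|\EE|)\ell_o-\sum_{x\notin\EE}\ell_x.
\end{equation}
The right-hand sides are integral.

(4) The canonical element of a Fock space is the exponential of that of its primitive part. Hence $\Theta=\Theta^\ff\Exp((v-v^{-1})\Omega_0)$, where
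\[p_r[v\Omega_0]=\sum_y\pi c_{y,r}\otimes\pi\ell_{y,r}=\sum_y(c_{y,r}-\ell_{o,r})\otimes\pi\ell_{y,r}.\]
The primitive space has dimension $O(q^r)$, so $p_r[\Omega_0]$ has bounded norm. Put $\Omega=(1\otimes\varrho)\Omega_0$. It is symmetric because $\varrho$ is an isometric involution.

The alphabet $\omega$ with $p_r[\omega]=\sum_{y\notin\EE}(\ell_{y,r}-\ell_{o,r})^{\otimes2}$ is integral by \eqref{eq:springer}. Using \eqref{eq:sigma} and $v^{1-e}=[e]-v[e-1]$, we obtain
\[v\Big(\Omega_0+\sigma_o\otimes z_o+\sum_{x\in\EE}[e_x-1]\sigma_x\otimes z_x\Big)=\omega+\sum_{x\in\EE}\sigma_x\otimes\sigma_x.\]
The description of the hyperplane shows that $\varrho c_x=c_{\varrho x}$, so $\varrho z_x=z_{\varrho x}$ for $x\in\EE$. It also shows that $\varrho z_o-z_{\varrho o}=\varrho\ell_o-\ell_{\varrho o}$, which is integral. Therefore $\Omega+G$ is integral.

Finally, put $l=z+\phi$. The alphabet $G(z,z)-G(\phi,\phi)=G(z,l)+G(l,z)-G(l,l)$ is integral by (3). So $\Exp(wG)$ is split, and hence so is $\Exp(w\Omega)$.
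\end{proof}

\section{Dual IC bases}\label{sec:IC}

\subsection{Duality and restriction}
Let $\fX$ be the stack of $\Lambda^\imath$-modules, and let $j:\fX^\alpha\to\fX$ be the stratum of rank $\alpha$. A point of $\fX^\alpha$ is a representation with a filtration whose successive quotients, from the top, are $K$, $H$, $\varrho K$, where $\dim K=\alpha$. So the homology map $h:\fX^\alpha\to\fM_\bd$ is smooth. Its relative dimension is $-n(\alpha,\bd)$, where
\[n(\alpha,\bd)=\langle\alpha,\alpha+\bd+\varrho\alpha\rangle+\langle\bd,\varrho\alpha\rangle.\]
For $f\in\ck(T)$ of degree $\bd$, put $[f]_\alpha=v^{n(\alpha,\bd)}j_!h^*f$. Define
\[(\Res f)(M,N)=v^{\frac12(\langle M,N\rangle-\langle N,M\rangle)}|\Hom_{\Lambda^\imath}(M,N)|^{-1}\sum_{\xi\in\Ext^1_{\Lambda^\imath}(M,N)}f(L_\xi).\]
Up to the twist, this is hyperbolic restriction. By \cite{Bra}, it preserves classes $\geq0$, and it commutes with bar after the two factors are exchanged. Under its transpose, the functionals $f\mapsto v^{-\langle M,M\rangle/2}f(M)$ multiply like the classes $[M]$ in (H1).

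\begin{lemma}\label{lem:formulas}
In the following formulas, $K$ runs over the representations of dimension $\beta$.

(1) We have $\ov{[f]_\alpha}=\sum_{0\leq\beta\leq\alpha}[\,\ov{N_\beta f}\,]_{\alpha-\beta}$, where $N_\beta f=v^{\langle\beta,\beta\rangle}\sum_K|\Aut K|\,1_K\,f\,1_{\varrho K}$. Nearby cycles in the parameter commute with $f\mapsto[f]_\alpha$.

(2) On pairs of modules of ranks $\alpha',\alpha''$ whose homologies have dimensions $\bd',\bd''$, the class $\Res[f]_\alpha$ equals $[F]_{\alpha',\alpha''}$. Here $\beta=\alpha-\alpha'-\alpha''$ and
\[F=v^{\langle\beta,\beta\rangle-\frac12(\bd',\bd'')+\frac12(\varrho\alpha'-\alpha',\bd'')-\frac12(\varrho\alpha''-\alpha'',\bd')}\sum_K|\Aut K|\,(1_K\otimes1)\,r(f)\,(1\otimes1_{\varrho K}),\]
with products taken separately in the two factors.
\end{lemma}

\begin{proof}
(1) Fix a graded vector space $C$ with an acyclic differential of rank $\gamma$. Consider the variety $Y$ of module structures on $W\oplus C$ whose differential is the direct sum of a variable one on $W$ and the given one on $C$. The space $C$ is projective and injective over the algebra of differentials. So chain maps to or from $C$ form spaces of constant dimension, and $Y$ is a vector bundle over the variety of module structures on $W$. The map $Y\to\fX$ records an embedding of $C$ and a complement to it. It is therefore smooth, with image the locus of rank $\geq\gamma$. Both maps preserve homology, so they identify $[f]_\alpha$ with $[f]_{\alpha-\gamma}$. It thus suffices to prove both assertions along the locus $i:\fM\to\fX$ where $\varepsilon=0$.

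Scaling $\varepsilon$ contracts $\fX$ to $\fM$. Hence $i^!=p_!$ on our complexes, where $p$ forgets $\varepsilon$, and $i^*$ commutes with nearby cycles \cite{Ri}. So $i^*\ov{[f]_\alpha}=\ov{p_![f]_\alpha}$. Counting the differentials on a representation by their kernels and images gives $p_![f]_\alpha=N_\alpha f$.

(2) Suppose first that $M,N$ have rank $0$. Then $\Ext^1_{\Lambda^\imath}(M,N)=\Ext^1(M,N)\oplus\Hom(M,\varrho N)$. Fix the second component, with kernel $M'$ and cokernel $\varrho N'$. The homology of $L_\xi$ is given by the image of $\xi$ under the surjection $\Ext^1(M,N)\to\Ext^1(M',N')$. Summing over the first component and dividing by $|\Hom(M,N)|$ gives $q^{-\langle M,N\rangle}v^{\langle M',N'\rangle}r(f)(M',N')$. Summing over the second component gives the formula.

If $M$ is acyclic of rank $\alpha'$, then $|\Ext^1_{\Lambda^\imath}(M,N)|/|\Hom_{\Lambda^\imath}(M,N)|=q^{-\langle\alpha',N\rangle}$. It follows that $\K_{\alpha'}\diamond$ is the transpose of $[f]_\alpha\mapsto[f]_{\alpha-\alpha'}$. The general case now follows from (H1).
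\end{proof}

Write $ft^{-\alpha}$ for $[f]_\alpha$. Let $\mathbf K(T)$ be the space of all formal sums $\sum f_{\alpha,\bd}t^\alpha$, where $\alpha\in\Z^\I$ and $f_{\alpha,\bd}\in\ck(T)\otimes\Q(v)$ has degree $\bd$. The formulas of Lemma~\ref{lem:formulas} define bar and $\Res$ on $\mathbf K(T)$, since each coefficient is a finite sum.

For a simple sheaf $\cg$ on $\fM\times T$, Lusztig's lemma gives a unique integral bar-invariant series $P_\cg\equiv\cg$. By the purity and support conditions for intermediate extensions \cite{BBD}, the terms of $t^{-\alpha}P_\cg$ of nonnegative rank form the class of the intersection complex of $(\fX^\alpha,h^*\cg)$. We call the $t^\alpha P_\cg$ simple sheaves as well. Geometric arguments apply to them, because any given coefficient can be computed after multiplying by $t^{-\alpha}$ with $\alpha$ large.

Let $\mathbf F\subset\mathbf K$ consist of the series with coefficients in $\ff$. Replacing $\Theta$ by $\Theta^\ff$ in Lemma~\ref{lem:formulas} defines maps $\psi$ and $\Res^\ff$ on $\mathbf F$. Cuspidal classes are central and their degrees lie in the radical of $(-,-)$. So bar and $\Res$ are the tensor products of these maps with maps on the cuspidal factor.

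In particular, the projection $\mathbf K\to\mathbf F$ given by the counit of $\cz$ intertwines bar with $\psi$ and $\Res$ with $\Res^\ff$. The finitely supported functionals on $\mathbf F$ thus form a subalgebra $\bigoplus_\alpha\K_\alpha\diamond\ff^*$ of the $\imath$Hall algebra. By induction on the degree in $\ff^*$, it is generated by the $B_i$ and $\K_i^{\pm1}$. So it is $\tUi$, and the transpose of $\psi$ is its bar-involution.

Apply the same factorization to the diagonal $\imath$quiver on $Q\sqcup Q$, keeping only the variables $t$ of the first copy. Since bar is an involution, the cuspidal factor of $\Theta$ is inverse to its conjugate. Hence \emph{$\Omega$ is bar-invariant}.

\subsection{Factorization of intersection complexes}
Until Proposition~\ref{prop:level}, we keep only the series invariant under $t^{\delta-\varrho\delta}$, and we replace basis elements by their orbit sums. The functionals on $\mathbf F$ then form $\UU$. Put $s=t^\delta$. Since $\Res\circ s=(s\otimes1)\Res=(1\otimes s)\Res$, we treat $s$ as a scalar, with $p_r[s]=s^r$.

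Let $\Omega'$ be the image of $\Omega$ under multiplication. For $\zeta\in\cz(T)$ and $f\in\mathbf F$, the factorization reads
\[\ov{\zeta f}=\ov\zeta\,\Exp((v^{-1}-v)s\Omega')\,\psi(f),\qquad \Res(\zeta f)=\Delta(\zeta)\Exp((v-v^{-1})s\Omega)\Res^\ff f.\]
Set
\[\Upsilon=\Exp(v^{-1}s\Omega'),\qquad \cm=\Upsilon\mathbf F,\qquad \ce=\Exp([2]s\Omega).\]
We identify $\cm$ with $\mathbf F$, and write $\nabla$ for $\Res^\ff$ on $\cm$. Thus $\nabla$ is the transpose of the product of $\UU$. The first formula gives $\ov{\Upsilon f}=\Upsilon\psi(f)$. Since $\Delta\Omega'=\Omega'\otimes1+1\otimes\Omega'+2\Omega$, for $f\in\cm$ we get
\begin{equation}\label{eq:factor}
\ov{\zeta f}=\ov\zeta\,\ov f,\qquad \Res(\zeta f)=\Delta(\zeta)\,\ce\,\nabla f.
\end{equation}

Let $\Pi$ be the projection which keeps the simple sheaves of cuspidal degree $0$ and kills the others. The sheaves it keeps are the $t^\alpha P_b\boxtimes\ch$, with $b\in\mathbf B$ and $\ch$ simple on $T$.

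\begin{proposition}\label{prop:factor}
The $t^\alpha P_b$, for $b\in\mathbf B$, form a topological basis of $\cm$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cusp}(4), $\Upsilon\equiv1$ and some $u$ splits $\Upsilon$. The integral elements of $\cm$ are the products of the integral unit $u\Upsilon$ with integral elements of $\mathbf F$. By unitriangularity in $t$, the projection $\Pi$ maps them bijectively onto the integral combinations of the $t^\alpha P_b$. The preimage of $P_b$ is bar-invariant. It is congruent to $b$, because $\Pi(\Upsilon b')\equiv b'$ for all $b'\in\mathbf B$. So it equals $P_b$.
\end{proof}

The letter $P$ will denote an element of this basis, and $\cm_\ca$ the lattice of integral elements of $\cm$. Operators on $\cm$ and on its completed tensor square are regarded as matrices in this basis. Every matrix below has finitely many nonzero entries in each row.

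Let $\zeta\in\cz(T)$ be a difference of effective classes. Define $\cs(\zeta)P$ to be the $\Z$-combination of simple sheaves congruent to $\zeta P$. By Lemma~\ref{lem:crystal}, its constituents have cuspidal degree $\deg\zeta$, and it is $\geq0$ if $\zeta$ is effective.

Now let $\zeta$ be a series with constant term $1$ whose other coefficients are cuspidal of positive degree. Define the operator
\[E_\zeta=(\Pi\circ\zeta)^{-1}\]
on $\cm$, with scalars extended by the auxiliary variables and by the $K(T)$. We use the same notation on $\fX\times\fX$.

\begin{lemma}\label{lem:E}
If $u$ splits $\zeta$, then $\zeta E_\zeta$ is integral and $E_\zeta\cm_\ca=u\cm_\ca$. Suppose also that $\zeta$ is bar-invariant and has coefficients in $\cl$. Then $\zeta E_\zeta=\cs(\zeta)$. Moreover $E_\zeta$ is the only bar-invariant operator congruent to $1$ which maps $\cm_\ca$ onto $u\cm_\ca$.
\end{lemma}

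\begin{proof}
The integral elements of $\zeta\cm$ form the lattice $u\zeta\cm_\ca$, and $\Pi$ maps it bijectively onto $\cm_\ca$. This is the first assertion. Under the extra assumptions, $\Pi\circ\zeta$ is bar-invariant and congruent to $1$. So $\zeta E_\zeta P$ is integral, bar-invariant and congruent to $\zeta P$. Two operators with the stated properties differ by an integral bar-invariant operator congruent to $1$, which must be $1$.
\end{proof}

\subsection{Braid group symmetries}
\begin{proposition}\label{prop:braid}
The contragredient of $\mathbf T_i$ extends to an automorphism of each $\mathbf K(T)$. It permutes the simple sheaves. It commutes with $s$, with $\Pi$, with multiplication by cuspidal classes, and with direct images in $T$.
\end{proposition}

\begin{proof}
The Fourier transform $\Phi$ which reverses the arrows at a $\varrho$-orbit of sinks preserves simple sheaves, products, coproducts and $\Theta$. By Lemma~\ref{lem:formulas}, we may therefore change the orientation and assume that $i$ is a sink. Let $\mathsf T$ be the contragredient of the isomorphism (H2), followed by $\Phi$.

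Let $f$ be supported on the representations with no summand $S_i$ or $S_{\varrho i}$, and let $\nu\in\N\alpha_i+\N\alpha_{\varrho i}$. Write $R$ for the reflection functor. Then
\begin{equation}\label{eq:T}
\mathsf T(\theta^{(\nu)}f\,t^\alpha)=v^k\,\Phi R(f)\,\theta^{(\varrho\nu)}t^{\alpha'}.
\end{equation}
Here $\alpha'$ depends only on $(\alpha,\nu)$, and $k$ depends only on the degrees. The map $\mathsf T$ preserves $\mathbf F$ \cite{Lus98}.

We claim that $\Phi z=Rz$ for cuspidal $z$. It suffices to treat one vertex. At this vertex the arrows form a map $V'\to V_i$ with $\dim V'=2\dim V_i$. The function $z$ is supported on surjections, and its value $z(K)$ depends on the kernel $K$. The condition $r_iz=0$ says that $\sum_{K\subset L}z(K)=0$ whenever $\dim L>\dim V_i$. Hence $z=\sum_Kz(K)1_{\ker\supset K}$, and so $\Phi z=\sum_Kz(K)1_{\mathrm{im}\subset K}$. Since $\Phi z$ is cuspidal, it is supported on injections. This proves the claim. As $\Phi R$ is multiplicative, it commutes with cuspidal multiplication. In particular $\mathsf T$ preserves the kernel of $\mathbf K\to\mathbf F$, and it restricts on $\mathbf F$ to the contragredient of $\mathbf T_i$.

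Next, $\mathbf T_i$ commutes with bar. By (H2) we need only consider $B_j$ with $j\neq i,\varrho i$. The module $RS_j$ is rigid and admits no nonzero differential, so it is an open point of $\fX$. Hence its normalized evaluation functional $\mathbf T_i(B_j)$ is bar-invariant.

Thus $\mathsf T$ commutes with $\psi$. In \eqref{eq:T}, take for $f$ the shifted constant sheaf, extended by zero. Comparing the values of both conjugates on the corresponding stratum gives $k=0$. It follows that $\mathsf T$ commutes with cuspidal multiplication, and then with bar on $\mathbf K(T)$.

If $f$ is the extension by zero of a simple sheaf, then both sides of \eqref{eq:T} come from extensions by zero of simple sheaves on locally closed strata. So $\mathsf T$ preserves integrality and $\cl$, and it permutes the residues of simple sheaves. Hence it permutes the simple sheaves. It preserves cuspidal degrees, so it commutes with $\Pi$.
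\end{proof}

Let $\{\K_\alpha\diamond C_b\}$ be the basis of $\UU$ dual to $\{t^{-\alpha}P_b\}$. For $b$ supported on a Dynkin sub-$\imath$quiver, the $P_b$ are the complexes used in \cite{LP2}. Put $m=\Pi\circ\Res$ on $\cm$. Then $m\geq0$, and \eqref{eq:factor} gives $\nabla=E_\ce\,m$.

\begin{theorem}\label{thm:IC}
The basis $\{\K_\alpha\diamond C_b\}$ is bar-invariant and is permuted by the $\mathbf T_i$. If $|b|\not\geq\delta$ and $|b|\not\geq\varrho\delta$, then left and right multiplication by $C_b$ have coefficients in $\N[v^{\pm1/2}]$.
\end{theorem}

\begin{proof}
The first assertion follows from Propositions~\ref{prop:factor} and~\ref{prop:braid}. Every nonconstant term of $E_\ce$ raises the degree of each of the two factors by at least $\delta$ or $\varrho\delta$. So the coefficients in question are entries of $m$.
\end{proof}

\section{Positive operators}\label{sec:op}

\subsection{Families in dimension $\delta$}
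In this subsection we work with one component of $Q$. A simple sheaf is \emph{external in $T$} if it has the form $\cg\boxtimes\ch$ with $\ch$ on $T$. We write $\int$ for the direct image with compact support along the parameters.

\begin{lemma}\label{lem:families}
There are $\mathsf r$ simple sheaves $\cf_j$ on $\fM_\delta\times\PP^1$, none of them external, such that the classes $\int\cf_j$ lie in $\ff$ and are linearly independent.
\end{lemma}

\begin{proof}
We construct them on $\fR_\delta$ and take intermediate extensions. The support map $\varphi:\fR_\delta\to\PP^1$ is, over a Zariski neighbourhood of $x$, the map $[\mathbb A^e/\mathbb G_m^e]\to\mathbb A^1$ given by $u_1\cdots u_e$, where $e=e_x$. Let $\IC_J$ be the shifted constant sheaf on $\{u_j=0,\ j\in J\}$. For $0<|J|<e$, it is a product in the tube of two classes of smaller dimension. So $\pi\IC_J=0$.

The first family is the constant sheaf on the graph of $\varphi$. Its integral is the constant sheaf, which is killed by $\pi$.

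For $x\in\EE$ and $0<k<e_x$, choose the coordinate on $\PP^1$ so that $x=0$ and $o=\infty$. Let $\cf$ be the intermediate extension of $\Kl_k(\tau\varphi)$, where $\tau$ is the parameter and $\Kl_k$ is the Kloosterman sheaf of rank $k$. We claim that $\int\cf=\sum_{|J|=k}\IC_J$ on $\fR_\delta$. This proves the lemma.

We use that $\Kl_k$ is totally wild at $\infty$ and that $H^*(\PP^1,j_*\Kl_k)=0$ \cite{Ka88}. Over $\varphi\in\mathbb G_m$, the substitution $\tau\mapsto\tau\varphi$ shows that $\int\cf=0$. Over $\varphi=\infty$, the sheaf $\cf$ has stalks only at $\tau=0,\infty$. By the support condition, these contribute only in negative perverse degrees. By hard Lefschetz, $\int\cf$ has no summand supported there.

It remains to compute on $\mathbb A^e$. Fix $J$ with $|J|=k$. By the definition of Kloosterman sums, $\cf$ is the Fourier transform, in the coordinates indexed by $J$, of the intersection complex of
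\[\Big\{\textstyle\prod_{j\in J}u_j^*=\tau\prod_{j\notin J}u_j\Big\}\subset\mathbb A^e\times\PP^1.\]
The projection of this hypersurface to $\mathbb A^e$ is proper and equivariant for the full coordinate torus. It is an isomorphism wherever one of the two products is nonzero. So its direct image is the constant sheaf plus shifted constant sheaves on coordinate subspaces on which both products vanish. After Fourier transform, $\int\cf$ is $\IC_J$ plus shifts of sheaves $\IC_{J'}$ with $J'$ incomparable to $J$. This holds for every $J$ of size $k$, and the claim follows.
\end{proof}

For a highest sheaf $\cf$ on $\fM_\delta\times T$, write
\[\cf-\pi\cf=\sum_\ch\phi(\cf,\ch)\boxtimes\ch,\qquad\phi(\cf,\ch)\in\ff_\delta,\]
where $\ch$ runs over the simple sheaves on $T$. Let $\cd$ be the abelian group generated by all the $\phi(\cf,\ch)$, for all $T$. Its elements are bar-invariant and lie in $v^{-1}\cl$.

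\begin{lemma}\label{lem:rank}
The map $\cd\otimes_\Z\Q(v)\to\ff_\delta$ is injective, and the $\int\cf_j$ form a basis of its image. The elements $\phi(\cf_j,\ch)$ with $\int\ch\neq0$ span $\cd\otimes\Q$.
\end{lemma}

\begin{proof}
Stratify $\fM_\delta$ into the nonregular locus, the homogeneous locus and the exceptional tubes. The first is killed by $\pi$. On an exceptional tube, the classes are generated by $p_1[\ell_x]$ and the $\IC_J$ with $0<|J|<e_x$. So Lemma~\ref{lem:cusp}(1) shows that $\cd\subset\ff_{\ca,\delta}+\sum_a\ca\,p_1[\phi_a]$.

By Lemma~\ref{lem:cusp}(3), the linear forms $\sigma_a$ give relations among the $p_1[\phi_a]$ modulo $\ff_\ca$. The quotient by $\ff_{\ca,\delta}$ is therefore killed by \eqref{eq:det}. After tensoring with $\Q$, it has dimension at most $2\mathsf r$, and $v-v^{-1}$ is invertible on it.

A bar-invariant Laurent polynomial vanishing at $\infty$ is zero. So $\cd\otimes\Q$ embeds in the bar-invariant part of this quotient, and $v-v^{-1}$ embeds it in the anti-invariant part. Hence $\cd$ has rank at most $\mathsf r$. On the other hand, the $\mathsf r$ elements $\int\cf_j=\sum_\ch(\int\ch)\phi(\cf_j,\ch)$ are independent. Both assertions follow.
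\end{proof}

\subsection{The Leibniz inequality}
\begin{lemma}\label{lem:external}
Let $\cf$ be a simple sheaf on $\fM_\delta\times T$ which is not external, and let $\zeta$ be effective. Then no constituent of $\cs(\zeta\,\pi\cf)P$ is external in $T$.
\end{lemma}

\begin{proof}
For $\ch$ simple on $T$, the function $\sum_\tau\ov{\ch(\tau)}\cf(-,\tau)$ is asymptotically orthogonal to every simple sheaf. So its norm tends to $0$. This remains true after applying $\pi$ and multiplying by $b\zeta$. Thus $b\zeta\,\pi\cf$ is asymptotically orthogonal to every sheaf external in $T$.
\end{proof}

For a sequence $\bj=(j_1,\dots,j_n)$ of the families in Lemma~\ref{lem:families}, put
\[X_\bj=\int_{(\PP^1)^n}\cs(\pi\cf_{j_1}\cdots\pi\cf_{j_n}).\]
Its degree is the sum of the degrees of the $\cf_{j_i}$. For an operator $Y$ on $\cm$, put
\[\partial Y=mY-(Y\otimes1+1\otimes Y)m.\]
For a series $\zeta$, put $D_\zeta=\Pi\Res\zeta E_\zeta$. By \eqref{eq:factor},
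\begin{equation}\label{eq:D}
\nabla E_\zeta=E_{\Delta(\zeta)\ce}\,D_\zeta.
\end{equation}

Take highest sheaves $\cg_1,\dots,\cg_n$, each of degree $\delta$ or $\varrho\delta$, over arbitrary parameter spaces. Take variables $y_i$ with $y_i^2=0$. The series $\zeta=\prod(1+y_i\pi\cg_i)$ is split by $u=\prod(1+y_i(\cg_i-\pi\cg_i))$, and $\Delta(\zeta)$ is split by $u\otimes u$.

Apply the uniqueness in Lemma~\ref{lem:E} to $\zeta$ and to $\Delta(\zeta)\Exp(w\Omega)$, and then set $w=[2]s$. We see that $E_\zeta$ and $D_\zeta$ depend only on $u$. The characterization in that lemma is preserved when we take the coefficient of a simple sheaf on the $i$th parameter space, change the sign of $y_i$, or identify two adjacent variables. The coefficients of $y_1\cdots y_n$ in $E_\zeta$ and $D_\zeta$ are therefore given by $\Z$-multilinear maps $E_n$ and $D_n$ on $\cd^n$, evaluated at the $\cg_i-\pi\cg_i$.

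\begin{proposition}\label{prop:leibniz}
We have $X_\bj=E_n(\int\cf_{j_1},\dots,\int\cf_{j_n})$. This is a bar-invariant operator on $\cm$ whose entries lie in $\sum_{|k|\leq n}\N v^k$. Moreover $D_n(\phi(\cf_{j_1},\ch_1),\dots,\phi(\cf_{j_n},\ch_n))\geq0$, and
\[\partial X_\bj\geq\sum_{\ch_1,\dots,\ch_n}\Big(\prod_i\int\ch_i\Big)D_n\big(\phi(\cf_{j_1},\ch_1),\dots,\phi(\cf_{j_n},\ch_n)\big)\geq0.\]
\end{proposition}

\begin{proof}
Take $\cg_i=\cf_{j_i}$, and put $z_I=\prod_{i\in I}\pi\cg_i$ for $I\subset\mathbf n=\{1,\dots,n\}$. The class $\cs(z_{\mathbf n})$ is the top coefficient of $\zeta E_\zeta$. Since $\int\pi\cg_i=0$, only the term without cuspidal factors survives integration. This gives the formula for $X_\bj$. The properties of its entries follow from the decomposition theorem.

By \eqref{eq:factor}, \eqref{eq:D} and Lemma~\ref{lem:E},
\[\Res\cs(z_{\mathbf n})=\sum_{I'\sqcup I''\sqcup I=\mathbf n}\cs\big((z_{I'}\otimes z_{I''})\ce\big)\,D_I.\]
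Here $D_I$ is the coefficient of $\prod_{i\in I}y_i$ in $D_\zeta$, so $D_\emptyset=m$, and $\cs$ is extended linearly in $v$ and $s$. The left-hand side is $\geq0$.

Its part of cuspidal degree $0$ is $D_{\mathbf n}$, which is therefore $\geq0$. Now consider a constituent of $\cs(z_{\mathbf n}\otimes1)mP$. By Lemma~\ref{lem:external}, it cannot occur in a term with $I\neq\emptyset$, since such a term is external in some parameter. It cannot occur in the remaining terms with $I=\emptyset$, since these have other cuspidal degrees. The same holds for $\cs(1\otimes z_{\mathbf n})mP$. Hence
\[\Res\cs(z_{\mathbf n})\geq\cs(z_{\mathbf n}\otimes1)m+\cs(1\otimes z_{\mathbf n})m+D_{\mathbf n}.\]
Apply $\int$ and then $\Pi$. Both preserve inequalities, and the result follows.
\end{proof}

\subsection{Domination}
For $\gamma\in\N\delta+\N\varrho\delta$, let $X_\gamma$ be the sum of all products $X_{\bj^1}\cdots X_{\bj^k}$ of total degree $\gamma$, where the sequences are nonempty. Put $X_0=1$. We use two classes of matrices.

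Let $\co_\gamma$ be the $\Q(v)$-span of the rational matrices whose entries are bounded in absolute value by those of $X_\gamma|_{v=1}$. Define $\co_{\gamma',\gamma''}$ in the same way from $X_{\gamma'}\otimes X_{\gamma''}$. We call a homogeneous operator \emph{dominated} if it lies in the space $\co$ of its degree. The following facts are immediate.
\begin{enumerate}
\item[(O1)] Products of dominated operators are dominated.
\item[(O2)] Applying a $\Q$-linear map $\Q(v)\to\Q(v)$ to all entries preserves domination.
\item[(O3)] If $Y\in\co_\gamma$ has Laurent polynomial entries, then $\pm Y\leq\mu X_\gamma$ for some $\mu\in\N[v^{\pm1}]$. The same holds for $\co_{\gamma',\gamma''}$.
\end{enumerate}
For (O3), apply a $\Q$-linear projection $\Q(v)\to\Q[v^{\pm1}]$ to the finitely many coefficients expressing $Y$, and use that the entries of $X_\gamma$ have bounded degrees.

For $\gamma\neq0$, let $\cj_\gamma$ consist of the Laurent polynomial matrices $J$ such that $\pm J\leq\mu\,\partial X_\gamma$ for some $\mu\in\N[v^{\pm1}]$. We have
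\[\partial(YY')=(\partial Y)Y'+(Y\otimes1+1\otimes Y)\partial Y'+(Y\otimes Y'+Y'\otimes Y)m.\]
By Proposition~\ref{prop:leibniz}, all terms are $\geq0$ when $Y,Y'$ are products of the $X_\bj$. Consequently
\begin{equation}\label{eq:ideal}
\begin{gathered}
(X_{\gamma'}\otimes X_{\gamma''})\,\cj_\gamma\,X_{\gamma'''}\subset\cj_{\gamma+\gamma'+\gamma''+\gamma'''},\\
(X_{\gamma'}\otimes X_{\gamma''})\,m\in\cj_{\gamma'+\gamma''}\quad\text{if }\gamma',\gamma''\neq0.
\end{gathered}
\end{equation}
By Lemma~\ref{lem:rank} and Proposition~\ref{prop:leibniz}, \emph{all values of $E_n$ are dominated, and all values of $D_n$ with $n>0$ lie in $\cj$}. For the second assertion, note that a nonzero $\int\ch$ is a nonzero element of $\N[v^{\pm1}]$.

We now pass to arbitrary symmetric functions. Let $\mathrm{Sym}$ be the ring of symmetric functions in formal alphabets $\xi_a$, $a\in A$. It is graded by giving $\xi_a$ the degree of $z_a$. Put $\zeta(y)=\Exp(\sum y_az_a)$. Define linear maps $E$, $E^{(2)}$ and $D$ on $\mathrm{Sym}$ by
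\[E_{\zeta(y)}=\sum_\lambda s_\lambda[y]E(s_\lambda),\qquad E_{\Delta(\zeta(y))\ce}=\sum_\lambda s_\lambda[y]E^{(2)}(s_\lambda),\qquad D_{\zeta(y)}=\sum_\lambda s_\lambda[y]D(s_\lambda).\]
In a mixed expression, these maps act on the variables $\xi$, and the cuspidal coefficients multiply the result. For example, $\cs(g[z])=E(g[z+\xi])$.

\begin{proposition}\label{prop:dom}
For homogeneous $g\in\mathrm{Sym}$, the operator $E(g)$ and all homogeneous coefficients of $E^{(2)}(g)$ are dominated. If $\deg g\neq0$, then $D(g)\in\cj_{\deg g}$.
\end{proposition}

\begin{proof}
Call $g$ \emph{multilinear} if it is a monomial in the $p_1[\xi_a]$. For such $g$, the operators $E(g)$ and $D(g)$ are values of $E_n$ and $D_n$.

\emph{Step 1: the map $D$.} By Lemma~\ref{lem:cusp}(2), the $D(s_\lambda)$ of a given multidegree are all $\geq0$ or all $\leq0$. A combination of them with positive coefficients is $D(g)$ with $g$ multilinear. So each of them lies in $\cj$.

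\emph{Step 2: a reduction for $E$.} We use induction on the degree. Consider the following pairs of alphabets $(\beta,\beta')$, one component of $Q$ at a time:
\[\text{(i)}\ \ \big([e_x]\xi_x,\ \xi_o\big),\ x\in\EE;\qquad\quad\text{(ii)}\ \ \Big(-\sum_{a\in A}v^{1-e_a}\xi_a,\ (v^2+1-|A|)\xi_o\Big).\]
The differences $\beta'-\beta$ are the linear forms $-\sigma_x$ and $v\sigma_o+\sum\sigma_x$. Since \eqref{eq:det} is nonzero, the elements $(s_\lambda[\beta']-s_\lambda[\beta])s_\nu$ span the augmentation ideal of $\mathrm{Sym}\otimes\Q(v)$. Here $\lambda$ is a partition of some $n>0$ and $\nu$ is a multipartition. Put
\[R_{\lambda,\nu}=E\big(s_\lambda[\beta[z]+\beta']\,s_\nu[z+\xi]\big).\]
We have $\Pi\circ\zeta(y)=E_{\zeta(y)}^{-1}$. So $\Pi R_{\lambda,\nu}$ equals $E((s_\lambda[\beta']-s_\lambda[\beta])s_\nu)$ plus a combination of products of values of $E$ of smaller degrees. It therefore suffices to show that $\Pi R_{\lambda,\nu}$ is dominated.

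We realize $R_{\lambda,\nu}P$ by a mixed complex, ignoring an overall sign and shift. Put $U=\PP^1\setminus A$. In case (i), let $\zeta_\lambda$ be the family $s_\lambda[\pi\ell_y]$ over $y\in U$. In case (ii), let $\zeta_\lambda$ be the projection by $\pi$ of the $\lambda$-part of the Springer sheaf over $\operatorname{Sym}^nU$. These classes are effective.

Let $\zeta_\lambda(\xi)$ be obtained by replacing $\pi\ell_{y,r}$ by $\pi\ell_{y,r}+p_r[\xi_o]$ in the formula given by \eqref{eq:springer}. Then
\[\cs(\zeta_\lambda s_\nu[z])=E\big(\zeta_\lambda(\xi)s_\nu[z+\xi]\big).\]
Indeed, the Schur coefficients of $\zeta_\lambda(\xi)$ are projections of finite direct images of Springer sheaves, hence effective. So the right-hand side is bar-invariant and congruent to $\zeta_\lambda s_\nu[z]$. It is also integral: $E_{\zeta(y)}$ is $\Exp(\sum y_a\phi_a)$ times an integral operator, and the substitution $\xi\mapsto\phi+\xi$ turns $\pi\ell_{y,r}$ back into $\ell_{y,r}$ and $z_a$ into $v^{e_a-1}\ell_a$.

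In case (i), take nearby cycles as $y\to x$. They commute with $\theta_i$ and ${}_ir$, hence with $\pi$. By Lemmas~\ref{lem:cusp}(1) and~\ref{lem:formulas}(1), the result has class $R_{\lambda,\nu}P$. In case (ii), integrate over $\operatorname{Sym}^nU$. Since $\sum_y\pi\ell_{y,r}=0$, the result again has class $R_{\lambda,\nu}P$.

In both cases the complex is a direct summand of the one obtained by replacing $s_\lambda$ by $p_1^n$ and $s_\nu$ by a multilinear element. So it suffices to show that the constituents of the latter complex, counted by weight and without signs, have dominated multiplicities.

\emph{Step 3: counting constituents.} In case (i), the nearby cycles are perverse, so there is no cancellation in their class. This class is a combination of the $\cs(g[z])P'$ with $g$ multilinear. By triangular elimination, its coefficient matrices are polynomials in values of the $E_k$. They are therefore dominated.

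In case (ii), we integrate over $U^n$, one variable at a time. Consider the perverse sheaves
\[\pm\cs\Big(g[z]\prod_{i\in I}\pi\ell_{y_i,1}\Big)P',\qquad g\text{ multilinear},\]
which are constant in the variables outside $I$. If $i\notin I$, integration in $y_i$ tensors with $H_c^*(U)$. If $i\in I$, then no constituent is constant in $y_i$, by Lemma~\ref{lem:external}. Since $U$ is an affine curve, the integral is perverse \cite[4.1.2, 4.2.6]{BBD}. So its constituents can be read off from its class. As before, this class is a combination of sheaves of the displayed form, with coefficient matrices that are polynomials in values of the $E_k$. Unsigned multiplicities are subadditive in distinguished triangles. After $n$ steps, (O1) and (O3) give the required bound. This proves the assertion for $E$.

\emph{Step 4: the map $E^{(2)}$.} Put $\eta=\Delta(\zeta(y))\Exp(w\Omega)$ and $\eta'=\Delta(\zeta(y))\Exp(-wG)$. The coefficients of $\eta'$ are combinations of the $g[z]\otimes g'[z]$, so those of $E_{\eta'}$ are dominated. The series $\eta/\eta'$ is an integral unit by Lemma~\ref{lem:cusp}(4). By Lemma~\ref{lem:E}, we get $E_\eta=E_{\eta'}B$ with $B$ integral and bar-invariant, and $E_\eta\equiv1$.

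These conditions determine $B$ recursively. If $E'_k$ and $B_k$ denote the components of degree $k$, then $B_n$ is the bar-invariant Laurent polynomial matrix congruent to $-\sum_{k>0}E'_kB_{n-k}$. By (O1) and (O2), all $B_n$ are dominated. So the coefficients of $E_\eta$ are dominated. Finally, set $w=[2]s$.
\end{proof}

\section{Positive bases}\label{sec:main}

\subsection{An integral basis}
Order $A$, and put
\[\mathsf q[z]=\sum_{a<b}G_{ab}z_az_b+\sum_aG_{aa}h_2[z_a].\]
Then $\mathsf q[z+z']=\mathsf q[z]+\mathsf q[z']+G(z,z')$. Define
\[\chi=\Exp([2]s\,\mathsf q[z]),\qquad\chi'=\Exp(-[2]s\,\mathsf q[-\xi]),\qquad Y=E(\chi').\]
The operator $Y$ is a bar-invariant power series in $s$ with constant term $1$. Its coefficient of $s^n$ has degree $\gamma_n=n(\delta+\varrho\delta)$.

\begin{proposition}\label{prop:integral}
We have $(Y\otimes Y)^{-1}\nabla Y=m+\sum_{n\geq1}s^nJ_n$, with $J_n\in\cj_{\gamma_n}$ integral.
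\end{proposition}

\begin{proof}
By \eqref{eq:D}, the left-hand side is $\sum_\lambda W_\lambda D(s_\lambda)$, where
\[W_\lambda=(Y\otimes Y)^{-1}E^{(2)}(s_\lambda^\perp\chi').\]
Here $s_\lambda^\perp$ is the skewing operator in the variables $\xi$. We first show that $W_\lambda$ is integral, treating $s$ as an indeterminate.

We have $\mathsf q[z]-\mathsf q[-\xi]=G(z,z+\xi)-\mathsf q[-z-\xi]$. The alphabets $\sum_aG_{ab}z_a$ are integral by Lemma~\ref{lem:cusp}(3). So we can write
\[\chi\chi'=\sum_k\kappa_k\,g_k[z+\xi],\]
where the $\kappa_k$ are integral cuspidal classes and $g_k\in\mathrm{Sym}\otimes\ca[s]$. It follows that $\chi Y=\sum\kappa_k\cs(g_k[z])$ is integral.

Next, skew this identity by $s_\lambda$ and apply $\Delta$ to its cuspidal part. We get
\[\Delta(\chi)\,\ce\,E^{(2)}(s_\lambda^\perp\chi')=\sum_k\Delta(\kappa_k)\,\ce\,E^{(2)}\big((s_\lambda^\perp g_k)[\Delta z+\xi]\big).\]
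The right-hand side is integral by Lemma~\ref{lem:E}. Moreover
\[\Delta(\chi)\ce=(\chi\otimes\chi)\Exp([2]s(\Omega+G)),\]
and the last factor is an integral unit. So $(\chi Y\otimes\chi Y)W_\lambda$ is integral. Apply $\Pi$. Since $\Pi\chi Y$ is integral with constant term $1$, we conclude that $W_\lambda$ is integral.

By Proposition~\ref{prop:dom} and (O3), each homogeneous coefficient $W$ of $W_\lambda$ satisfies $\pm W\leq\mu\,X_{\gamma'}\otimes X_{\gamma''}$ for some $\mu$. For $\lambda\neq\emptyset$ we have $D(s_\lambda)\in\cj$. So these terms lie in $\cj$ by \eqref{eq:ideal}.

For $\lambda=\emptyset$ we have $D(1)=m$. The part of $E^{(2)}(\chi')$ of degree $0$ in the second factor is $Y\otimes1$. So the corresponding part of $W_\emptyset$ is $1$, and likewise for the first factor. Every other coefficient of $W_\emptyset$ has $\gamma',\gamma''\neq0$. Its product with $m$ lies in $\cj$, again by \eqref{eq:ideal}.
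\end{proof}

\subsection{The positive correction}
Write $b^*\in\ff^*$ for the dual canonical basis.

\begin{theorem}\label{thm:main}
There is a homogeneous basis $\{\K_\alpha\diamond\mathbf C_b\}$ of $\UU$ which is bar-invariant, is permuted by the $\mathbf T_i$, and has structure constants in $\N[v^{\pm1/2}]$. It satisfies
\[\mathbf C_b\in C_b+\sum_{\alpha\in\N^\I}\K_{\delta+\alpha}\diamond\ff^*\ \subset\ b^*+\sum_{0\neq\alpha\in\N^\I}\K_\alpha\diamond\ff^*.\]
\end{theorem}

\begin{proof}
Let $M_1,M_2,\ldots$ be bar-invariant elements of $\N[v^{\pm1}]$, and put
\[V=1+\sum_{n\geq1}M_ns^nX_{\gamma_n}.\]
By the definition of $\partial$,
\[mV=(V\otimes V)m-\big((V-1)\otimes(V-1)\big)m+\sum_nM_ns^n\,\partial X_{\gamma_n}.\]
Combining this with Proposition~\ref{prop:integral} and \eqref{eq:ideal}, we obtain
\[(YV\otimes YV)^{-1}\,\nabla\,YV=m+\sum_{n\geq1}s^n\big(M_n\,\partial X_{\gamma_n}+J'_n\big).\]
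Here $J'_n\in\cj_{\gamma_n}$ is integral and depends only on $M_1,\dots,M_{n-1}$. By the definition of $\cj_{\gamma_n}$, we can choose the $M_n$ successively so that $M_n\partial X_{\gamma_n}+J'_n\geq0$. The matrix of $\nabla$ in the basis $\{YVt^{-\alpha}P_b\}$ then has entries in $\N[v^{\pm1/2}]$.

The operator $YV$ commutes with all $t^\alpha$. So the dual basis has the form $\{\K_\alpha\diamond\mathbf C_b\}$, and its structure constants are the entries just considered. It is bar-invariant because $Y$ and $V$ are.

The operators $Y$ and $V$ are built from $s$, $\Pi$, cuspidal multiplications and direct images in the parameters. By Proposition~\ref{prop:braid}, they commute with the braid symmetries. Since these symmetries permute the $t^\alpha P_b$, they permute the new basis.

Finally, $YV-1$ is divisible by $s$, and its coefficients involve only nonnegative powers of $t$. This gives the last assertion.
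\end{proof}

By homogeneity, $\mathbf C_b=C_b$ unless $|b|\geq\delta+\varrho\delta$. This completes the proof of Theorem~B.

\subsection{Quantum loop algebras}
\begin{corollary}\label{cor:loop}
Let $\mathfrak g$ be simple of type ADE. The quantum loop algebra $\mathbf U_v(L\mathfrak g)$ has a bar-invariant basis with structure constants in $\N[v^{\pm1/2}]$. It is permuted by the affine braid group, and it contains the rescaled dual canonical bases of the halves $\mathbf U^+$ and $\mathbf U^-$ generated by the affine Chevalley generators.
\end{corollary}

\begin{proof}
In the diagonal case $\tUi$ is the Drinfeld double, and the $\K_i$ are its Cartan generators $K_i,K_i'$ \cite[\S2]{LP2}. The loop algebra is obtained from $\UU$ by setting the central elements $K_iK_i'$ and $K_\delta$ equal to $1$. The group they generate acts freely on our basis and is stable under the braid group. So the basis descends. If $b$ is supported on one component, then $\mathbf C_b=b^*$ by homogeneity.
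\end{proof}

\begin{proposition}\label{prop:level}
In the diagonal case, $\tUi$ itself has no homogeneous basis $\{\K_\alpha\diamond\mathbf C_b\}$ with $\mathbf C_b\in b^*+\sum_{0\neq\alpha\in\N^\I}\K_\alpha\diamond\ff^*$ and with structure constants in $\Z[v^{\pm1/2}]$.
\end{proposition}

\begin{proof}
Suppose there is one. Let $f$ and $f'$ run over the dual canonical bases of the first and second components. By homogeneity they belong to the basis. By unitriangularity, the products $\K_\alpha f'f$ form another basis of its integral span.

Let $f,f'$ have degrees $\delta,\varrho\delta$, and discard all terms involving a generator $\K_i$ of the second component. By Lemma~\ref{lem:formulas}(2), every product in the order $f'f$ then reduces to its leading term. The same formula shows that the coefficient of $\K_\delta$ in $ff'$ is $\Theta^\ff(f,\varrho f')$. Hence the inverse Gram matrix of $\mathbf B$ in degree $\delta$ is integral.

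The element $p_1[\phi_o]$ is the orthogonal projection of $p_1[\ell_o]$ to $\ff$, and the scalar products of $p_1[\ell_o]$ with $\mathbf B$ have denominator $v^2-1$. So $(v^2-1)p_1[\phi_o]$ is integral. Let $\cf$ be the intermediate extension of $p_1[\ell_o]$ to $\fM_\delta$. Modulo $\ff_\ca$, the element $\cf-\pi\cf\in\cd$ equals $p_1[\phi_o]$. It is therefore killed there both by $v^2-1$ and by the coprime polynomial \eqref{eq:det}. As in Lemma~\ref{lem:rank}, it is zero.

So $\cf$ is cuspidal. It is then supported on $\fR$, so $\cf=p_1[\ell_o]$. But this class is not orthogonal to the constant function, which lies in $\ff$. This is a contradiction.
\end{proof}

\end{document}
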